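\documentclass[]{amsart}

\newcommand{\bc}{\mathbb{C}}
\newcommand{\be}{\mathbb{E}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\bh}{{\rm B}(\mathcal{H})}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\cbnorm}[1]{\Vert#1\Vert_{{\rm cb}}}
\newcommand{\mat}[2]{{\rm M}_{#1}(#2)}
\newcommand{\col}[2]{{\rm C}_{#1}(#2)}
\newcommand{\hcb}{H_{\rm cb}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[]{Hochschild cohomology of simple C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} For every simple unital C$^*$-algebra $A$ we prove that the completely
bounded Hochschild groups $\hcb^n(A,A)$ vanish for all $n\geq1$, which extends Sakai's
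theorem on derivations to all degrees. The ordinary groups $H^n(A,A)$ vanish for all
$n\geq1$ if $A$ is purely infinite, and $H^2(A,A)=0$ if $A$ is nuclear and of real rank
zero. We also show that a simple unital C$^*$-algebra which is the range of a completely
bounded projection on $\bh$ must be injective.
\end{abstract}

\maketitle

\section{Introduction}

An {\em $n$-cochain} on a C$^*$-algebra $A$ with values in a Banach $A$-bimodule $Z$ is a
bounded $n$-linear map from $A^n$ to $Z$ (an element of $Z$ if $n=0$). The
{\em coboundary} of an $(n-1)$-cochain $g$ is given by
\begin{align*}
(\delta g)(a_1,\ldots,a_n)={}&a_1g(a_2,\ldots,a_n)
+\sum_{j=1}^{n-1}(-1)^jg(a_1,\ldots,a_ja_{j+1},\ldots,a_n)\\
&+(-1)^ng(a_1,\ldots,a_{n-1})a_n,
\end{align*}
and a cochain $f$ with $\delta f=0$ is a {\em cocycle}. The {\em Hochschild group}
$H^n(A,Z)$ consists of $n$-cocycles modulo coboundaries. If $Z$ is an operator bimodule and
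only completely bounded cochains are admitted, one obtains the group $\hcb^n(A,Z)$.
Derivations of a C$^*$-algebra are inner in two basic cases: for von Neumann algebras, by
the theorem of Kadison and Sakai, and for simple unital C$^*$-algebras, by a theorem of Sakai
\cite{Sa}. Thus $H^1(A,A)=0$ in both cases, and in both one may ask whether the same is true
in higher degrees.

For von Neumann algebras this question goes back to Kadison and Ringrose \cite{KR} and has
a large literature (see \cite{JKR}, \cite{CES}, \cite{CPSS} and the book \cite{SS}). Its
central result is the theorem of Christensen and Sinclair that $\hcb^n(M,M)=0$ for every
von Neumann algebra $M$ (\cite{CS2}, \cite[Chapter 4]{SS}). The proof replaces a completely
bounded map $\phi$ on $M$ by averages of the form
\begin{equation}\label{11} a\mapsto\sum_iv_i^*\phi(v_ia),\ \ \ \mbox{where}\ \
\sum_iv_i^*v_i=1,
\end{equation}
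and extracts a module map from them by weak* compactness. For simple C$^*$-algebras no such
compactness is available, and the question has remained open. We know of no earlier
determination of $H^n(A,A)$ or $\hcb^n(A,A)$, for any $n\geq2$, for a simple unital $A$
which is neither a von Neumann algebra nor injective; this includes the UHF algebras, the
Cuntz algebras and the Calkin algebra. Here we settle the completely bounded form of the
question for all simple unital C$^*$-algebras, and its bounded form for all purely infinite
ones.

Our substitute for compactness resembles an argument in Magajna's paper \cite{M}. It is shown there
\cite[3.1, 3.2]{M} that a completely contractive bimodule map on the operators between two
cyclic Hilbert modules is completely isometric, and is block diagonal, as soon as it has norm
one at the rank one operator formed from the cyclic vectors. The off-diagonal corners vanish
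because, put next to the corner which already carries the full norm, they would make the norm
larger. We apply similar reasoning to an average (\ref{11}) of almost minimal norm. If such an
average is far from being a module map, the failure can be exhibited as an off-diagonal
corner, and compression to a suitable cyclic module shows that this corner may be taken
bounded below. Then the adjacent diagonal corner, which is again an average, has a definitely
smaller norm.

In Section 3 we prove in this way that, for simple unital $A$, the averages (\ref{11}) of any
completely bounded map come arbitrarily close to a module map {\em in the completely bounded
norm}. The map may depend on further variables and may take its values in the injective
envelope $I(A)$. In Section 4 we deduce that $\hcb^n(A,Z)=0$ for all $n\geq1$ and every
closed $A$-subbimodule $Z$ of $I(A)$, in particular for $Z=A$. Another consequence is that
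$A$ is injective if it is the range of a completely bounded projection on $\bh$. This was
proved for von Neumann algebras by Christensen and Sinclair (\cite{CS1}, \cite{CS2}) and by
Pisier \cite{Pi}, and it is false for general C$^*$-algebras (see \cite{FP}).

The last two sections concern cocycles which are merely bounded. In Section 5 we show that
$H^n(A,A)=0$ for all $n\geq1$ if $A$ is simple, unital and purely infinite. In Section 6 we
show that $H^2(A,A)=0$ if $A$ is simple, unital, nuclear and of real rank zero, for instance
a UHF algebra. For stably finite simple algebras we do not decide whether the bounded groups
vanish in degrees $n\geq3$.

The facts about operator spaces, operator modules and injective envelopes which we use
without comment are all in \cite{BLM}.

\section{Preliminaries and notation}

From now on $A$ is a unital C$^*$-algebra and all modules are unital and complete. We write
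$\mat{k,q}{X}$ for the $k\times q$ matrices over an operator space $X$, $\col{k}{X}$ for the
columns $\mat{k,1}{X}$, and $x^{(r)}$ for the direct sum of $r$ copies of a matrix $x$.

The {\em injective envelope} $I(A)$ (\cite{H}, \cite[Chapter 4]{BLM}) is an injective
C$^*$-algebra containing $A$, with the same unit. It is {\em essential}: a complete
contraction on $I(A)$ is completely isometric whenever its restriction to $A$ is. A simple
unital C$^*$-algebra $A\ne\bc$ is {\em purely infinite} if for each nonzero positive $a\in A$
there is $s\in A$ with $s^*as=1$. Such an algebra contains any finite number of isometries
with mutually orthogonal ranges \cite[Section 4.1]{R}.

Let $Y_2,\ldots,Y_n$ be operator spaces, $Z$ an operator left $A$-module and
$$\phi:A\times Y_2\times\cdots\times Y_n\to Z$$
a bounded multilinear map. We abbreviate $(y_2,\ldots,y_n)$ to $y$ (which is absent if
$n=1$). The map $\phi$ is applied to matrices of compatible sizes by the rule of matrix
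multiplication:
$$\phi(a,y)_{ij}=\sum_{j_1,\ldots,j_{n-1}}
\phi(a_{ij_1},(y_2)_{j_1j_2},\ldots,(y_n)_{j_{n-1}j}).$$
Direct sums of tuples $y$ are formed componentwise, and $y$ is called contractive if all its
components are. The definition gives $\phi(a^{(r)},y^{(r)})=\phi(a,y)^{(r)}$ and
\begin{equation}\label{21}
\phi\left(\left[\begin{array}{c}a\\a'\end{array}\right],y\right)=
\left[\begin{array}{c}\phi(a,y)\\ \phi(a',y)\end{array}\right],\ \ \ \
\phi([a\ \ a'],y\oplus y')=[\phi(a,y)\ \ \phi(a',y')].
\end{equation}
Let $\norm{\phi}_N$ be the supremum of $\norm{\phi(a,y)}$ over all contractive $a$ and $y$
whose matrices have at most $N$ rows and columns. So $\norm{\phi}=\norm{\phi}_1$ and
$\cbnorm{\phi}=\sup_N\norm{\phi}_N$. The {\em defect} of $\phi$ is the multilinear map
$$\Delta\phi(b,a,y)=b\phi(a,y)-\phi(ba,y).$$
This formula remains valid for matrices, and $\Delta\phi=0$ means that $\phi$ is a left
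module map in its first variable.

An {\em isometric column} is an element $V=(v_i)\in\col{k}{A}$, for some $k$, such that
$V^*V=1$. The corresponding {\em average} of $\phi$ is
$$\phi^V(a,y)=V^*\phi(Va,y)=\sum_iv_i^*\phi(v_ia,y).$$
If $W=(w_j)$ is another isometric column, then so is $V\cdot W:=(v_iw_j)_{i,j}$, and
$(\phi^V)^W=\phi^{V\cdot W}$. Thus an average of an average of $\phi$ is an average of
$\phi$. For a matrix $a$ with $m$ rows we have
\begin{equation}\label{22}
\phi^V(a,y)=V^{(m)*}\phi(V^{(m)}a,y)=\phi(a,y)-V^{(m)*}\Delta\phi(V^{(m)},a,y),
\end{equation}
and consequently
\begin{equation}\label{23} \cbnorm{\phi^V}\leq\cbnorm{\phi}\ \ \ \mbox{and}\ \ \
\cbnorm{\phi^V-\phi}\leq\cbnorm{\Delta\phi}.
\end{equation}

The link with cohomology is the following computation of Christensen and Sinclair. Let $Z$ be
a bimodule, $f:A^n\to Z$ a cocycle ($n\geq1$), and put
$$g_V(a_1,\ldots,a_{n-1})=f^V(1,a_1,\ldots,a_{n-1}).$$
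Multiply the equation $(\delta f)(v_i,a_1,\ldots,a_n)=0$ on the left by $v_i^*$ and sum over
$i$. The first two terms of the expansion contribute $f-f^V$, and the remaining ones
contribute $a_1g_V(a_2,\ldots,a_n)-(\delta g_V)(a_1,\ldots,a_n)$. Hence
\begin{equation}\label{24}
(f-\delta g_V)(a_1,\ldots,a_n)=-\Delta f^V(a_1,1,a_2,\ldots,a_n).
\end{equation}

\section{Module maps obtained by averaging}

\begin{theorem}\label{th31} Let $A$ be simple, let $Z$ be a closed left $A$-submodule of
$I(A)$ and let $\phi:A\times Y_2\times\cdots\times Y_n\to Z$ be completely bounded. Then some
sequence of averages of $\phi$ converges in the completely bounded norm to a map $\psi$ with
$\Delta\psi=0$.
\end{theorem}

We shall derive the Theorem from part (i) of Lemma \ref{le33}; part (ii) is intended for
Section 5. Both parts depend on the next lemma, in which a separation argument, of the kind
familiar from the averaging characterizations of C$^*$-simplicity \cite{K}, produces a cyclic
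module.

\begin{lemma}\label{le32} Let $A$ be simple and let $h\in\mat{p}{I(A)}$ be self-adjoint. If
the inequality $h\leq0$ fails, then $t^*h^{(r)}t\geq1$ for some $r$ and some
$t\in\col{pr}{A}$. If $A$ is purely infinite, $p=1$ and $h\in A$, one can take $r=1$.
\end{lemma}

\begin{proof} The elements $t^*h^{(r)}t$ form a convex cone in the self-adjoint part of
$I(A)$, and it suffices to show that this cone meets the open cone of invertible positive
elements. If it does not, the Hahn--Banach theorem gives a state $\omega$ on $I(A)$ such that
$\omega(t^*ht)\leq0$ for all $t\in\col{p}{A}$. Let $\pi$ be the GNS representation of
$\omega$, with the cyclic vector $\xi$, and let $\rho(z)$ be the compression of $\pi(z)$ to
the cyclic $A$-module $\h=[\pi(A)\xi]$. Then $\rho:I(A)\to\bh$ is unital and completely
positive. Its restriction to $A$ is a representation, which is faithful since $A$ is simple.
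By essentiality $\rho$ is completely isometric, hence a complete order embedding. The vectors
$(\pi(t_i)\xi)_i$, where $t\in\col{p}{A}$, are dense in $\h^p$, so the inequalities
$\omega(t^*ht)\leq0$ say that $[\rho(h_{ij})]\leq0$. Therefore $h\leq0$, contrary to the
assumption.

For the last statement choose $s\in A$ with $s^*h_+^2s=1$ and take $t=h_+^{1/2}s$.
\end{proof}

\begin{lemma}\label{le33} Let $A$ and $Z$ be as in Theorem \ref{th31}, let
$\phi:A\times Y_2\times\cdots\times Y_n\to Z$ be a bounded multilinear map and
$\varepsilon>0$.

(i) If $\phi$ is completely bounded and $\cbnorm{\Delta\phi}>2\varepsilon$, then there is an
isometric column $W$ such that
$$\cbnorm{\phi^W}^2\leq\cbnorm{\phi}^2-\varepsilon^2.$$

(ii) If $A$ is purely infinite, $Z=A$ and $\norm{\Delta\phi}>2\varepsilon$, then there is an
isometric column $W$ such that
$$\norm{\phi^W}_N^2\leq\norm{\phi}_{2N}^2-\varepsilon^2\ \ \ \mbox{for all}\ N.$$
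\end{lemma}

\begin{proof} (i) Choose contractive $b\in\mat{p,k}{A}$, $a\in\mat{k,q}{A}$ and $y$ with
$\norm{\Delta\phi(b,a,y)}>2\varepsilon$. As is usual in the study of zero products (see
\cite{ABEV}), we write the defect by means of a row and a column whose product is $0$. Put
$$x=\frac{1}{\sqrt2}\,[\,b\ \ -1_p\,],\ \ \ \
u=\frac{1}{\sqrt2}\left[\begin{array}{c}a\\ba\end{array}\right],\ \ \ \ c=\phi(u,y).$$
Then $x$ and $u$ are contractions, $xu=0$, and $xc=\frac12\Delta\phi(b,a,y)$ by (\ref{21}).
So $\norm{xc}>\varepsilon$, and the element
$$h=xcc^*x^*-\varepsilon^2xx^*\in\mat{p}{I(A)}$$
does not satisfy $h\leq0$. Let $r$ and $t$ be given by Lemma \ref{le32}, and set
$U=x^{(r)*}t$, a column over $A$. Then $U^*u^{(r)}=0$ and
$$U^*(cc^*)^{(r)}U\geq1+\varepsilon^2U^*U.$$
In particular $\norm{c}^2U^*U\geq1$, so that $U^*U$ is invertible. The isometric column
$W=U(U^*U)^{-1/2}$ satisfies
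\begin{equation}\label{31} W^*u^{(r)}=0\ \ \ \mbox{and}\ \ \
W^*(cc^*)^{(r)}W\geq\varepsilon^2.
\end{equation}

Now let $a'\in\mat{m,q'}{A}$ and $y'$ be arbitrary contractive arguments of compatible sizes,
and form the block matrix
$$e=[\,W^{(m)}a'\ \ \ u^{(rm)}\,].$$
By the first relation in (\ref{31}) we have $e^*e=a'^*a'\oplus(u^*u)^{(rm)}$, so $e$ is a
contraction. By (\ref{21}) and (\ref{22})
$$W^{(m)*}\phi(e,y'\oplus y^{(rm)})=[\,\phi^W(a',y')\ \ \ (W^*c^{(r)})^{(m)}\,].$$
Multiplying this row by its adjoint and using the second relation in (\ref{31}), we obtain
\begin{equation}\label{32} \phi^W(a',y')\phi^W(a',y')^*+\varepsilon^2\leq
\norm{\phi(e,y'\oplus y^{(rm)})}^2.
\end{equation}
The right side is at most $\cbnorm{\phi}^2$, and (i) follows by taking the supremum over
$a'$ and $y'$.

(ii) In this case $b$, $a$ and the components of $y$ can be chosen to be $1\times1$ matrices.
Then $h\in A$, so we may take $r=1$, and $W\in\col{2}{A}$. If the sizes of $a'$ and $y'$ are
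at most $N$, those of $e$ and $y'\oplus y^{(m)}$ are at most $2N$. Hence the right side of
(\ref{32}) is at most $\norm{\phi}_{2N}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th31}] Given $\varepsilon>0$, choose an average $\phi'$
of $\phi$ such that
$$\cbnorm{\phi'}^2<\inf_V\cbnorm{\phi^V}^2+\varepsilon^2.$$
All averages of $\phi'$ are averages of $\phi$, so Lemma \ref{le33}(i) forces
$\cbnorm{\Delta\phi'}\leq2\varepsilon$. By repeated use of this fact we find maps
$\phi_0=\phi,\phi_1,\phi_2,\ldots$, each an average of the preceding one, with
$\cbnorm{\Delta\phi_j}\leq2^{-j}$ for $j\geq1$. By (\ref{23})
$\cbnorm{\phi_{j+1}-\phi_j}\leq2^{-j}$ for $j\geq1$. Thus $(\phi_j)$ converges in the
completely bounded norm, and its limit has defect $0$.
\end{proof}

We record one more consequence of Lemma \ref{le32}, which is used only in Section 6. For
$z\in I(A)$ and an isometric column $V$ put $z^V=\sum_iv_i^*zv_i$.

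\begin{corollary}\label{co34} Let $A$ be simple, $p\in A$ a nonzero projection, $z\in I(A)$
and $\eta>0$. There exist an isometric column $V$ with entries in $pA$ and a scalar $\lambda$
such that $\norm{z^V-\lambda}\leq\eta$.
\end{corollary}

\begin{proof} Suppose first that $z=z^*$ and let $\lambda$ be the maximum of its spectrum.
Lemma \ref{le32}, applied to $z-\lambda+\eta/2$, gives a column $t$ for which $t^*t$ is
invertible and $W=t(t^*t)^{-1/2}$ satisfies $\lambda-\eta/2\leq z^W\leq\lambda$. These
inequalities survive any further averaging.

In general, by simplicity there is an isometric column $V_0$ with entries in $pA$. Apply the
first paragraph to the real part of $z^{V_0}$, obtaining $W_1$, and then to the imaginary part
of $z^{V_0\cdot W_1}$, obtaining $W_2$. The column $V=V_0\cdot W_1\cdot W_2$ has the required
properties.
\end{proof}

\section{On completely bounded cocycles and projections}

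\begin{theorem}\label{th41} Let $A$ be a simple unital C$^*$-algebra, $Z$ a closed
$A$-subbimodule of $I(A)$ and $n\geq1$. Every completely bounded cocycle $f:A^n\to Z$ is the
coboundary of a cochain $g$ with values in $Z$ such that $\cbnorm{g}\leq\cbnorm{f}$. In
particular
$$\hcb^n(A,A)=0\ \ \ (n\geq1).$$
\end{theorem}

\begin{proof} By Theorem \ref{th31} some averages $f^{V_j}$ converge in the completely
bounded norm to a map $\psi$ with $\Delta\psi=0$, and $\cbnorm{\psi}\leq\cbnorm{f}$ by
(\ref{23}). The cochains $g_{V_j}$ then converge to $g:=\psi(1,\cdot,\ldots,\cdot)$. Passing
to the limit in (\ref{24}) gives $f=\delta g$.
\end{proof}

Derivations from $A$ into itself are completely bounded, so the case $n=1$, $Z=A$ is Sakai's
theorem. Finite factors and countably decomposable factors of type III are simple
C$^*$-algebras, so for them we also recover the theorem of Christensen and Sinclair.

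\begin{example} Neither simplicity nor the presence of a unit can be omitted from the last
assertion of Theorem \ref{th41}. Let $K$ be the algebra of compact operators on $\ell^2$. An
operator outside $K+\bc1$ implements a completely bounded derivation of the simple algebra
$K$, and of the unital algebra $K+\bc1$, which is not inner in either of them.
\end{example}

The following corollary says that $A$ is relatively injective as a left module over itself,
in the terminology of \cite{FP}. For von Neumann algebras this property was established by
Paulsen \cite{Pa}.

\begin{corollary}\label{co42} Let $A$ be simple, let $E\subseteq F$ be operator left
$A$-modules and suppose that there is a completely bounded linear projection $P$ from $F$
onto $E$. Then each completely bounded module map $T:E\to A$ has an extension to a module map
$\tilde{T}:F\to A$ with $\cbnorm{\tilde{T}}\leq\cbnorm{T}\cbnorm{P}$.
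\end{corollary}

\begin{proof} The map $\phi(a,y)=TP(ay)$ on $A\times F$ satisfies
$\cbnorm{\phi}\leq\cbnorm{T}\cbnorm{P}$. For every isometric column $V$ we have
$\phi^V(a,y)=\phi^V(1,ay)$ for all $y\in F$, and $\phi^V(1,y)=Ty$ for $y\in E$. The limit
$\psi$ from Theorem \ref{th31} inherits both properties, and $\psi(a,y)=a\psi(1,y)$. So we
may take $\tilde{T}=\psi(1,\cdot)$.
\end{proof}

\begin{corollary}\label{co43} Let $A\subseteq\bh$ be a simple C$^*$-algebra containing the
identity operator. If there is a completely bounded projection from $\bh$ onto $A$, then $A$
is injective.
\end{corollary}

\begin{proof} Corollary \ref{co42}, applied to the identity map of $A$, yields a completely
bounded projection from $\bh$ onto $A$ which is a left $A$-module map. By a theorem of Frank
and Paulsen \cite[Section 3]{FP} every unital C$^*$-subalgebra of $\bh$ admitting such a
projection is injective.
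\end{proof}

\section{Purely infinite algebras}

\begin{theorem}\label{th51} Let $A$ be a simple unital purely infinite C$^*$-algebra and
$n\geq1$. Every bounded cocycle $f:A^n\to A$ is the coboundary of a cochain $g$ with values
in $A$ such that $\norm{g}\leq2(n+1)\norm{f}$. In particular
$$H^n(A,A)=0\ \ \ (n\geq1).$$
\end{theorem}

We shall not need a completely bounded cocycle in the class of $f$. Each application of Lemma
\ref{le33}(ii) only doubles the size of the matrices involved, so it is enough to control one
matrix norm, fixed in advance. This is done by a variant of the standard reduction to
multimodular cocycles (\cite{JKR}, \cite[Chapter 3]{SS}).

\begin{lemma}\label{le52} Suppose that $A$ contains isometries $s_1,\ldots,s_N$ with mutually
orthogonal ranges. For each bounded cocycle $f:A^n\to A$ there is a cochain $g$ with values in
$A$ such that $\norm{g}\leq n\norm{f}$ and $\norm{f-\delta g}_N\leq\norm{f}$.
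\end{lemma}

\begin{proof} Let $v_0,\ldots,v_n$ be chosen independently and uniformly from
$\{s_1,\ldots,s_N\}$, and let $\be$ denote the expectation. Writing $b_i=v_{i-1}a_iv_i^*$,
define
\begin{align*}
f'(a_1,\ldots,a_n)&=\be\,v_0^*f(b_1,\ldots,b_n)v_n,\\
g(a_1,\ldots,a_{n-1})&=\sum_{j=0}^{n-1}(-1)^j\,\be\,
v_0^*f(b_1,\ldots,b_j,v_j,a_{j+1},\ldots,a_{n-1}).
\end{align*}
Clearly $\norm{g}\leq n\norm{f}$. To see that $f-\delta g=f'$, expand the equation
$$\sum_{j=0}^{n}(-1)^j\,\be\,v_0^*(\delta f)(b_1,\ldots,b_j,v_j,a_{j+1},\ldots,a_n)=0.$$
In the $j$-th summand there are two terms in which the argument $v_j$ is absorbed, one to the
left and one to the right, and they have the signs $+$ and $-$, respectively. Since
$b_{j+1}v_{j+1}=v_ja_{j+1}$, the second of them cancels the first such term of the next
summand. What is left of these terms is $f(a_1,\ldots,a_n)$, from $j=0$, and
$-f'(a_1,\ldots,a_n)$, from $j=n$. For the other terms use $v_0^*b_1=a_1v_1^*$ and
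$b_ib_{i+1}=v_{i-1}a_ia_{i+1}v_{i+1}^*$, and renumber the independent variables $v_i$. They
add up to $-(\delta g)(a_1,\ldots,a_n)$.

It remains to estimate $\norm{f'}_N$. Let $w_0,\ldots,w_n$ be independent Haar distributed
unitaries in $\mat{N}{\bc}$, and consider the rows $S_l=[s_1\ \cdots\ s_N]w_l$, which satisfy
$S_l^*S_l=1_N$. By the orthogonality relations for the entries of $w_l$, the entries of $S_l$
satisfy
$$\be\,(S_l)_{\alpha}^*\otimes(S_l)_{\beta}=
\frac{\delta_{\alpha\beta}}{N}\sum_{i=1}^Ns_i^*\otimes s_i.$$
Consequently, for $a_1,\ldots,a_n\in\mat{N}{A}$,
$$f'(a_1,\ldots,a_n)=\be\,S_0^*f(S_0a_1S_1^*,\ldots,S_{n-1}a_nS_n^*)S_n.$$
On the right side $f$ is evaluated at elements of $A$, of norms at most $\norm{a_i}$. So
$\norm{f'}_N\leq\norm{f}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th51}] Assume that $\norm{f}\leq1$. By Lemma \ref{le52}
with $N=2^{17}$ there is a cocycle $f'=f-\delta g'$ with $\norm{g'}\leq n$ and
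$\norm{f'}_N\leq1$. Put $\phi_0=f'$. As long as $l\leq16$ and $\norm{\Delta\phi_l}>1/2$,
Lemma \ref{le33}(ii) with $\varepsilon=1/4$ provides an average $\phi_{l+1}$ of $\phi_l$, and
by induction
$$\norm{\phi_{l+1}}_{2^{16-l}}^2\leq1-\frac{l+1}{16}.$$
This is impossible for $l=16$. So the process stops at an average $\phi_l$ of $f'$ with
$\norm{\phi_l}\leq1$ and $\norm{\Delta\phi_l}\leq1/2$. By (\ref{24}) the cochain
$g''=\phi_l(1,\cdot,\ldots,\cdot)$ satisfies $\norm{f'-\delta g''}\leq1/2$.

We have shown that for every cocycle $f$ there is a cochain $g_0=g'+g''$ with
$$\norm{g_0}\leq(n+1)\norm{f}\ \ \ \mbox{and}\ \ \ \norm{f-\delta g_0}\leq\norm{f}/2.$$
Apply this to the cocycle $f-\delta g_0$ to get $g_1$, and so on. Then $g=\sum_jg_j$
converges, $\norm{g}\leq2(n+1)\norm{f}$ and $f=\delta g$.
\end{proof}

Theorem \ref{th51} needs neither separability nor nuclearity. It covers the unital Kirchberg
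algebras, in particular the Cuntz algebras, as well as the Calkin algebra of a separable
Hilbert space. Johnson \cite{J1} and Raeburn and Taylor \cite{RT} proved that the conclusion
of the following corollary holds for each Banach algebra $A$ with $H^2(A,A)=H^3(A,A)=0$.

\begin{corollary} Let $A$ be simple, unital and purely infinite, and let $\varepsilon>0$. If
$m$ is an associative bilinear product on $A$ which is sufficiently close in norm to the given
one, then there is an invertible linear map $T$ on $A$ such that
$\norm{T-{\rm id}}<\varepsilon$ and $T(m(a,b))=T(a)T(b)$ for all $a,b\in A$.
\end{corollary}

\section{On the second cohomology group}

For finite algebras the columns given by Lemma \ref{le32} may be arbitrarily long, and the
argument of Section 5 breaks down. In degree $2$ this can be circumvented by passing to
derivations into $I(A)/A$.

\begin{theorem}\label{th61} If $A$ is a simple unital nuclear C$^*$-algebra of real rank
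zero, then $H^2(A,A)=0$. This holds in particular for all simple unital AF algebras.
\end{theorem}

\begin{remark}\label{re62} Nuclearity will be used as follows. By Haagerup's theorem
\cite[3.1]{Ha} a unital nuclear C$^*$-algebra $B$ has a virtual diagonal of norm one. Hence,
if $X$ is a Banach $B$-bimodule with contractive actions, each cocycle $F$ with values in $X$
is the coboundary of a cochain $G$ with values in $X^{**}$ such that $\norm{G}\leq\norm{F}$.
We need two special cases.

(i) If $A$ is nuclear, $p\in A$ is a projection, $B=pAp$ and $X=pI(A)p$, then $G$ can be
chosen with values in $X$. Indeed, $I(A)$ is injective, so we may compose $G$ with a
conditional expectation from $I(A)^{**}$ onto $I(A)$.

(ii) If $X$ is an operator $B$-bimodule, then so is $X^{**}$. Therefore every bounded
derivation $D:B\to X$ satisfies $\cbnorm{D}\leq2\norm{D}$.
\end{remark}

Recall from \cite{BP} that real rank zero passes to corners, and implies that nonzero
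hereditary subalgebras contain nonzero projections and that self-adjoint elements can be
approximated by those with finite spectrum.

\begin{lemma}\label{le63} Let $A$ have real rank zero and let $g:A\to I(A)$ be a bounded
linear map such that $\delta g$ takes its values in $A$. For a projection $p\in A$ define
$$g_p:pAp\to pI(A)p,\ \ \ g_p(a)=pg(a)p-apg(p)p.$$
Then for each $\eta>0$ there is a nonzero $p$ with $\norm{\delta g_p}\leq\eta$.
\end{lemma}

\begin{proof} We first show that for each $\kappa>0$ there is a nonzero projection $p\in A$
such that
\begin{equation}\label{61} \norm{(p-e)g(e)(p-e)}\leq\kappa\ \ \ \mbox{for all projections}\
e\in pAp.
\end{equation}
Suppose that (\ref{61}) fails for $p$ and $e$. The element
$$w=(p-e)g(e)(p-e)=-(p-e)(\delta g)(e,e)(p-e)$$
belongs to $A$, and for some $\lambda\in\{\pm1,\pm i\}$ the positive part of
${\rm Re}(\lambda w)-\frac{\kappa}{2}(p-e)$ is nonzero. A nonzero projection $p'$ in the
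hereditary subalgebra of $A$ generated by this positive part satisfies
$$p'\leq p-e\ \ \ \mbox{and}\ \ \ p'\,{\rm Re}(\lambda g(e))\,p'\geq\frac{\kappa}{2}\,p'.$$
If (\ref{61}) failed for all nonzero $p$, then, starting from $p_0=1$, we would obtain
projections $e_l\leq p_{l-1}$ and $0\ne p_l\leq p_{l-1}-e_l$, and scalars $\lambda_l$ of
modulus one, with $p_l\,{\rm Re}(\lambda_lg(e_l))\,p_l\geq\frac{\kappa}{2}p_l$. The $e_l$ are
mutually orthogonal, so compression by $p_L$ would give
$$\frac{L\kappa}{2}\leq\Big\Vert g\Big(\sum_{l=1}^L\lambda_le_l\Big)\Big\Vert\leq\norm{g}$$
for every $L$, which is absurd.

Let $p$ satisfy (\ref{61}) and let $e\in pAp$ be a projection. We have
$(p-e)g_p(e)(p-e)=(p-e)g(e)(p-e)$. Since $g_p(p)=0$, we also have
$eg_p(e)e=-eg_p(p-e)e=-eg(p-e)e$. So (\ref{61}), applied to $e$ and to $p-e$, gives
\begin{equation}\label{62}
\norm{(\delta g_p)(e,e)}=\norm{eg_p(e)e-(p-e)g_p(e)(p-e)}\leq\kappa.
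\end{equation}

Now choose such a projection $q_k$ for $\kappa=1/k$, $k=1,2,\ldots$. Let $B$ and $X$ be the
quotients of the $\ell^{\infty}$-direct sums of the algebras $q_kAq_k$ and $q_kI(A)q_k$,
respectively, by the sequences tending to $0$. The maps $g_{q_k}$ have norms at most
$2\norm{g}$ and induce a bounded linear map $\gamma:B\to X$. By (\ref{62})
$(\delta\gamma)(e,e)=0$ if $e$ is represented by a sequence of projections. If $e$ and $e'$
are represented by termwise orthogonal sequences of projections, this applies also to $e+e'$,
so $(\delta\gamma)(e,e')+(\delta\gamma)(e',e)=0$. By real rank zero each self-adjoint $a\in B$
is a limit of finite real linear combinations of such mutually orthogonal projections, hence
$(\delta\gamma)(a,a)=0$. By polarization this holds for all $a\in B$, which means that
$\gamma$ is a Jordan derivation. Johnson \cite{J2} proved that every bounded Jordan derivation
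from a C$^*$-algebra into a Banach bimodule is a derivation. Thus $\delta\gamma=0$, that is,
$\norm{\delta g_{q_k}}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th61}] Let $f:A^2\to A$ be a bounded cocycle. By Remark
\ref{re62}(i) $f=\delta g$ for a bounded linear map $g:A\to I(A)$. Denote by a dot the passage
to the operator $A$-bimodule $Q=I(A)/A$. Then $\dot{g}:A\to Q$ is a derivation. We claim that
for each $\eta>0$ there is $t\in Q$ such that
\begin{equation}\label{63} \norm{t}\leq2\norm{\dot{g}}\ \ \ \mbox{and}\ \ \
\norm{\dot{g}-\delta t}\leq4\eta.
\end{equation}

Choose $p$ by Lemma \ref{le63}. By Remark \ref{re62}(i) there is a linear map
$G:pAp\to pI(A)p$ with $\delta G=\delta g_p$ and $\norm{G}\leq\eta$. By the same remark the
derivation $g_p-G$ equals $\delta z$ for some $z\in pI(A)p$. Since $pg(p)p=pf(p,p)p$ belongs
to $A$, it follows that
\begin{equation}\label{64} p\dot{g}(a)p=\dot{G}(a)+a\dot{z}-\dot{z}a\ \ \ (a\in pAp).
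\end{equation}
This shows that $\dot{G}:pAp\to pQp$ is a derivation, so $\cbnorm{\dot{G}}\leq2\eta$ by Remark
\ref{re62}(ii). By Corollary \ref{co34} there is an isometric column $V$ with entries in $pA$
such that the class $\zeta$ of $z^V$ in $Q$ has norm at most $\eta$. Put $t=V^*\dot{g}(V)$.
Then $\norm{t}\leq\cbnorm{\dot{g}}\leq2\norm{\dot{g}}$, and $\dot{g}(V^*)V=-t$ because
$V^*V=1$. For $a\in A$ the matrix $VaV^*$ has its entries in $pAp$. Using first the Leibniz
rule and then (\ref{64}), we get
$$\dot{g}(a)-(at-ta)=V^*\dot{g}(VaV^*)V=V^*\dot{G}(VaV^*)V+a\zeta-\zeta a.$$
The right side has norm at most $4\eta\norm{a}$, which proves (\ref{63}).

The derivation $\dot{g}-\delta t$ is again induced by a bounded map from $A$ to $I(A)$ with
the coboundary $f$, namely by $g-\delta\tau$, where $\dot{\tau}=t$. So the claim can be
applied repeatedly. We obtain $t_0,t_1,\ldots\in Q$ such that
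$$\norm{t_j}\leq2^{1-j}\norm{\dot{g}}\ \ \ \mbox{and}\ \ \
\norm{\dot{g}-\delta(t_0+\cdots+t_j)}\leq2^{-j-1}\norm{\dot{g}}.$$
Let $\sigma\in I(A)$ represent $\sum_jt_j$. Then $g-\delta\sigma$ takes its values in $A$, and
its coboundary is $f$.
\end{proof}

In degrees $n\geq3$ the corresponding reduction leads to an $(n-1)$-cocycle with values in
$Q$, and one would need a primitive which lifts to a bounded map into $I(A)$. The argument
above gives no control of such liftings. By Theorem \ref{th41} a nonzero class in $H^n(A,A)$,
for simple unital $A$, cannot contain a completely bounded cocycle. Whether such a class exists
for some stably finite $A$, for example for a UHF algebra and $n=3$, is left open.

\begin{thebibliography}{99}

\bibitem{ABEV} J. Alaminos, M. Bre\v{s}ar, J. Extremera and A. R. Villena, {\em Maps
preserving zero products}, Studia Math. {\bf 193} (2009), 131--159.

\bibitem{BLM} D. P. Blecher and C. Le Merdy, {\em Operator algebras and their modules: an
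operator space approach}, Oxford Univ. Press, Oxford, 2004.

\bibitem{BP} L. G. Brown and G. K. Pedersen, {\em C$^*$-algebras of real rank zero}, J. Funct.
Anal. {\bf 99} (1991), 131--149.

\bibitem{CES} E. Christensen, E. G. Effros and A. M. Sinclair, {\em Completely bounded
multilinear maps and C$^*$-algebraic cohomology}, Invent. Math. {\bf 90} (1987), 279--296.

\bibitem{CPSS} E. Christensen, F. Pop, A. M. Sinclair and R. R. Smith, {\em Hochschild
cohomology of factors with property $\Gamma$}, Ann. of Math. {\bf 158} (2003), 635--659.

\bibitem{CS1} E. Christensen and A. M. Sinclair, {\em On von Neumann algebras which are
complemented subspaces of $B(H)$}, J. Funct. Anal. {\bf 122} (1994), 91--102.

\bibitem{CS2} E. Christensen and A. M. Sinclair, {\em Module mappings into von Neumann
algebras and injectivity}, Proc. London Math. Soc. {\bf 71} (1995), 618--640.

\bibitem{FP} M. Frank and V. I. Paulsen, {\em Injective envelopes of C$^*$-algebras as
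operator modules}, Pacific J. Math. {\bf 212} (2003), 57--69.

\bibitem{Ha} U. Haagerup, {\em All nuclear C$^*$-algebras are amenable}, Invent. Math.
{\bf 74} (1983), 305--319.

\bibitem{H} M. Hamana, {\em Injective envelopes of C$^*$-algebras}, J. Math. Soc. Japan
{\bf 31} (1979), 181--197.

\bibitem{J1} B. E. Johnson, {\em Perturbations of Banach algebras}, Proc. London Math. Soc.
{\bf 34} (1977), 439--458.

\bibitem{J2} B. E. Johnson, {\em Symmetric amenability and the nonexistence of Lie and Jordan
derivations}, Math. Proc. Cambridge Philos. Soc. {\bf 120} (1996), 455--473.

\bibitem{JKR} B. E. Johnson, R. V. Kadison and J. R. Ringrose, {\em Cohomology of operator
algebras III. Reduction to normal cohomology}, Bull. Soc. Math. France {\bf 100} (1972),
73--96.

\bibitem{KR} R. V. Kadison and J. R. Ringrose, {\em Cohomology of operator algebras I. Type I
von Neumann algebras}, Acta Math. {\bf 126} (1971), 227--243.

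\bibitem{K} M. Kennedy, {\em An intrinsic characterization of C$^*$-simplicity}, Ann. Sci.
\'Ec. Norm. Sup\'er. {\bf 53} (2020), 1105--1119.

\bibitem{M} B. Magajna, {\em Injective cogenerators among operator bimodules}, arXiv preprint,
August 2005.

\bibitem{Pa} V. I. Paulsen, {\em Relative Yoneda cohomology for operator spaces}, J. Funct.
Anal. {\bf 157} (1998), 358--393.

\bibitem{Pi} G. Pisier, {\em The operator Hilbert space $OH$, complex interpolation and tensor
norms}, Mem. Amer. Math. Soc. {\bf 122} (1996), no. 585.

\bibitem{RT} I. Raeburn and J. L. Taylor, {\em Hochschild cohomology and perturbations of
Banach algebras}, J. Funct. Anal. {\bf 25} (1977), 258--266.

\bibitem{R} M. R{\o}rdam, {\em Classification of nuclear, simple C$^*$-algebras}, in:
Encyclopaedia Math. Sci. {\bf 126}, Springer, Berlin, 2002, 1--145.

\bibitem{Sa} S. Sakai, {\em Derivations of simple C$^*$-algebras}, J. Funct. Anal. {\bf 2}
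(1968), 202--206.

\bibitem{SS} A. M. Sinclair and R. R. Smith, {\em Hochschild cohomology of von Neumann
algebras}, London Math. Soc. Lecture Note Ser. {\bf 203}, Cambridge Univ. Press, Cambridge,
1995.

\end{thebibliography}

\end{document}
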